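\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\K{{\mathbb K}}
\def\PP{{\mathbb P}}
\def\cS{{\mathcal S}}
\def\le{\leqslant}
\def\ge{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ua}{U^{\rm app}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hyp}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Shock-free sound waves]{Global shock-free sound waves of finite energy
in a gas with periodic entropy}
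\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the one-dimensional compressible Euler equations near a state of rest
with smooth, periodic entropy. In a polytropic gas of constant entropy, every
small nontrivial wave of finite energy breaks. We prove that this fails for every
non-constant entropy profile: there is an infinite-dimensional family of classical
solutions of finite energy which exist for all positive times. They are modulated
Bloch waves, which decay like $t^{-1/2}$ and carry a logarithmic phase shift. The
proof combines a multi-scale expansion with a stability estimate based on wave
action.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The steepening of sound waves into shocks is one of the basic phenomena of gas
dynamics. In Lagrangian coordinates, a smooth one-dimensional flow is governed by
the {\it compressible Euler equations}
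\begin{equation}\label{euler}
\partial_t v-\partial_x u=0,\qquad \partial_t u+\partial_x p(v,S)=0,\qquad
\partial_tS=0,\qquad x\in\R .
\end{equation}
Here $v$ is the specific volume, $u$ the velocity and $S$ the entropy. The pressure
$p$ is smooth with $\partial_vp<0$, the main example being the polytropic gas
$p=e^Sv^{-\gamma}$, $\gamma>1$. For such a gas and constant $S$, the work of
P.~D. Lax \cite{Lax} shows that every small, nontrivial disturbance of a constant
state which vanishes at infinity becomes singular in finite time. Breakdown
theorems for localized perturbations of constant states in larger systems are due
to John \cite{Jo} and Liu \cite{Liu}. For large data and entropy of bounded
variation, see \cite{CPZ}.

System \eqref{euler} has many other states of rest, namely all triples
$(v_0(x),0,S(x))$ with constant pressure $p(v_0,S)=p_0$. It has long been suspected
that a {\it periodic} entropy can prevent shocks, through repeated reflection.
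Evidence first came from the asymptotic equations of resonant acoustics
\cite{MRS, Pe}, and later from computations for layered elastic media
\cite{LY, KL}. Ketcheson and Russo \cite{KR} observed that localized pulses of
moderate size in a gas with periodic entropy do not seem to break, and explained
this by a formal dispersive approximation. This leads to the following question:
\begin{quote}
{\it Can a nontrivial sound wave of finite energy, traveling through a periodic
state of rest, remain free of shocks for all positive times?}
\end{quote}
The closest rigorous result known to us is that of Temple and Young \cite{TY}, who
construct solutions which are periodic in space and time, for non-resonant entropy
profiles. These are standing waves of infinite energy on the line. Shock-free flows
containing contact discontinuities are studied in \cite{CY}. To our knowledge, the
question above has not been answered for any non-constant periodic profile.

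We show that the answer is positive for {\it all} smooth periodic states of rest
with non-constant acoustic impedance, however weak the variation may be. For a
polytropic gas, this covers every non-constant $S$. In suitable variables, the
disturbance $U(t,y)\in\R^2$ solves a quasilinear equation whose linear part is a
periodic Dirac operator. Let $\omega(k)$ be the lowest positive Bloch band of this
operator, $\Phi(y;k)$ the periodic part of the Bloch wave, and $k_0(\xi)$ the wave
number with group velocity $\xi$. Our main result, Theorem~\ref{thm:main}, provides
classical solutions on $[1,\infty)\times\R$ such that
\begin{equation}\label{asy}
U(t,y)=\frac{2\eps}{\sqrt t}\re\Big(A_0(\xi)\,\Phi\big(y;k_0(\xi)\big)\,
e^{i\theta(t,y)}\Big)+\mathcal O\Big(\frac\eps t\Big),\qquad \xi=\frac yt,
\end{equation}
uniformly in $y$, where
\begin{equation}\label{theta}
\theta=t\big(\xi k_0(\xi)-\omega(k_0(\xi))\big)-\eps^2\varphi(\xi)\log t,
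\qquad \varphi=g_\ast|A_0|^2 .
\end{equation}
The real function $g_\ast(\xi)$ depends only on the medium. The profile $A_0$ is any
smooth function with compact support in the set of group velocities of the band,
from which finitely many points have been removed, and $\eps>0$ is small.

Our starting point is the method by which Arbunich and Sparber \cite{AS}, following
\cite{BLP, GMS}, derive nonlinear Dirac equations in honeycomb structures. One
expands in modulated Bloch waves, reads off the amplitude equations from Fredholm's
alternative, and carries the expansion far enough to pay for the losses in a
nonlinear stability estimate. A {\it Dirac point} is present in our problem too. It
lies at zero frequency, and the associated massless Dirac system governs the mean
flow driven by the wave. The role of the semi-classical parameter is now played by
$1/t$, and we solve backwards from $t=\infty$, as in the construction of modified
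wave operators \cite{Oz} and in the compactness argument of \cite{Me}.

The stability argument of \cite{AS} does not extend to this setting. The gradient
of \eqref{asy} decays only like $t^{-1/2}$, so that Gronwall's lemma produces a
factor $e^{C\eps\sqrt t}$, which no finite expansion can compensate. Nor can the
quadratic terms be removed by a normal form \cite{Sh}, because the wave can be in
three-wave resonance with modes of the higher bands. Our main task is to prove a
{\it polynomial} bound without any assumption on these resonances. We use that the
lowest band is always strictly concave. A wave in this band therefore cannot decay
into two others, and all remaining resonant interactions preserve the {\it wave
action} of a perturbation. Very long and very short waves are treated separately.
The distinction between stable and unstable resonances, and the need for a special
weight at zero frequency, are familiar from Schneider's work on the NLS
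approximation over finite time scales \cite{Sc1, Sc2}.
\medskip

Section~\ref{sec:pre} contains the Dirac form of \eqref{euler} and the properties of
the lowest band. The approximate solution is built in Section~\ref{sec:multi}, and
the equation linearized around it is studied in Section~\ref{sec:lin}. The main
theorem is stated and proved in Section~\ref{sec:stab}. In
Section~\ref{sec:const} we compare it with the case of constant entropy.

\section{Mathematical preliminaries}\label{sec:pre}

\subsection{Periodic states of rest}
Throughout Sections \ref{sec:pre}--\ref{sec:stab} we impose:

\begin{hyp}\label{ass}
The functions $v_0>0$ and $S$ are smooth and periodic with a common period,
$p(v_0,S)=p_0$ is constant, and the impedance $c=\sqrt{-\partial_vp(v_0,S)}$ is not
constant.
\end{hyp}

Let $y=\int_0^xdx'/c(x')$ be the travel time. After multiplying $t$ and $x$ by the
same constant, which leaves \eqref{euler} unchanged, the period in $y$ equals one.
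Set
\[
U_1=c^{3/2}(v_0-v),\quad U_2=c^{1/2}u,\quad b=\frac{\partial_yc}{2c},\quad
n(y,U_1)=\frac{p(v,S)-p_0}{c^{1/2}}-U_1 .
\]
The function $n$ is smooth near $U_1=0$, periodic in $y$, and
$n=q_2(y)U_1^2+q_3(y)U_1^3+\mathcal O(U_1^4)$. With $e_1=(1,0)^\top$, system
\eqref{euler} becomes
\begin{equation}\label{NLD}
\partial_tU+iH\big(U+n(y,U_1)e_1\big)=0,\qquad
iH=\begin{pmatrix}0&\partial_y-b\\ \partial_y+b&0\end{pmatrix}.
\end{equation}
We shall use the matrices
\[
\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
E=e_1e_1^\top=\tfrac12(1+\sigma_3).
\]
The operator $H$ is self-adjoint on $L^2(\R;\C^2)$. It anticommutes with $\sigma_3$
and with complex conjugation. By ellipticity, the Sobolev norm $\|V\|_r$ of order
$r\in\R$ is equivalent to $\|(1+H^2)^{r/2}V\|$, where $\|\cdot\|$ is the $L^2$ norm.
The Bloch transform decomposes $H$ into the operators $H(k)=H+k\sigma_1$ on
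$L^2(\R/\Z;\C^2)$, which have compact resolvent. Inner products are antilinear in
the first argument.

\subsection{The Dirac point and the lowest band}
Put $\K=(-\pi,0)\cup(0,\pi)$ and
\[
\omega(k)=\min\{|\tau|:\tau\in\sigma(H(k))\},\qquad
c_\ast=\Big(\int_0^1c\,dy\int_0^1c^{-1}dy\Big)^{-1/2}.
\]
Since $c$ is not constant, the Cauchy--Schwarz inequality gives $c_\ast<1$.

\begin{lemma}\label{lem:band}
\begin{enumerate}
\item The kernel of $H(0)$ is two-dimensional. If $\PP$ is the orthogonal projection
onto it, then $\mathsf C=\PP\sigma_1\PP$ has the eigenvalues $\pm c_\ast$ on this
kernel. For small $|\kappa|$, the spectrum of $H(\kappa)$ near zero consists of
analytic eigenvalues $\tau_\pm(\kappa)=\pm c_\ast\kappa+\mathcal O(\kappa^2)$, with
analytic orthonormal eigenfunctions $\Phi_\pm(\kappa)$.
\item The function $\omega$ is continuous, even and $2\pi$-periodic. For $k\in\K$,
the numbers $\pm\omega(k)$ are simple eigenvalues of $H(k)$. On $(0,\pi)$, the
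function $\omega$ is analytic, $0<\omega'<c_\ast$, and $\omega''<0$.
\item If $k_1,k_2\notin2\pi\Z$, then $\omega(k_1-k_2)<\omega(k_1)+\omega(k_2)$.
\item For every $N$, the following set is finite:
\[
\mathcal R_N=\{k\in\K:\ m\omega(k)\in\sigma(H(mk))\text{ for some }2\le m\le N\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The kernel of $H(0)$ is spanned by $(c^{-1/2},0)^\top$ and $(0,c^{1/2})^\top$. In the
normalized basis, $\mathsf C=c_\ast\sigma_1$. The rest of (1) is Rellich's theorem
\cite[Ch.~VII]{Ka}.

Let $M(z)$ be the monodromy matrix of $H\psi=z\psi$, that is, of
$\psi'=(iz\sigma_1-b\sigma_3)\psi$. Then $\det M=1$ and $|M(z)|\le Ce^{|z|}$. The
function $\Delta=\frac12\operatorname{tr}M$ is entire, even, and real on $\R$, and
$z\in\sigma(H(k))$ if and only if $\Delta(z)=\cos k$. For $k\in\K$ all eigenvalues
are simple, since $e^{ik}\ne e^{-ik}$. The functions $f_1=c^{1/2}\psi_1$ and
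$f_2=c^{-1/2}\psi_2$ solve $f_1'=izcf_2$, $f_2'=izc^{-1}f_1$, and iteration gives
\[
\Delta(z)=1-\frac{z^2}{2c_\ast^2}+\mathcal O(z^4).
\]
By self-adjointness, $\Delta^{-1}([-1,1])\subset\R$. Hence $\Delta$ has no critical
point with value in $(-1,1)$. As it takes the value $-1$, it decreases from $1$ to
$-1$ on some interval $[0,\omega_1]$. Thus $\Delta=\cos q$ on $(-\omega_1,\omega_1)$,
where $q$ is odd and analytic, $q'>0$ and $q'(0)=1/c_\ast$. On $[0,\pi)$, the
function $\omega$ is the inverse of $q$.

To prove concavity we continue $q$ to the upper half-plane, as in \cite{MO}. For
$\im z>0$, exactly one eigenvalue of $M(z)$ lies in the open unit disc, and near
$(-\omega_1,\omega_1)$ it equals $e^{iq(z)}$. So $q$ extends holomorphically, and
$\im q>0$ is the logarithm of the spectral radius of $M$. In particular, $\im q$ is
continuous up to $\R$, with an even boundary value $\varrho\ge0$ which vanishes on
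$[-\omega_1,\omega_1]$. The Herglotz representation yields
\[
q'(z)=q_\infty+\frac1\pi\int_\R\frac{\varrho(\tau)}{(\tau-z)^2}\,d\tau,\qquad
q_\infty=\lim_{r\to\infty}\frac{\im q(ir)}r\le1 .
\]
Since $q'(0)>1$, we have $\varrho\not\equiv0$. Consequently
\[
q''(z)=\frac2\pi\int_{\omega_1}^\infty\varrho(\tau)
\big((\tau-z)^{-3}-(\tau+z)^{-3}\big)\,d\tau>0,\qquad 0<z<\omega_1,
\]
which proves (2). Assertion (3) holds because $\omega$ is an increasing, strictly
concave function of $\operatorname{dist}(k,2\pi\Z)$ which vanishes at zero.

Finally, $m\omega(k)\in\sigma(H(mk))$ means that $\omega(k)$ is a zero of the entire
function $\Delta(mz)-T_m(\Delta(z))$, where $T_m$ is the Chebyshev polynomial. This
function does not vanish identically, because $q(mz)>mq(z)$ for small $z>0$. It
therefore has finitely many zeros in $[0,\omega_1]$.
\end{proof}

By (2), $\omega'$ maps $\K$ diffeomorphically onto an open subset of
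$(-c_\ast,c_\ast)$. We call its inverse $k_0$. For $k\in\K$, let $\Phi(\cdot\,;k)$ be
a normalized eigenfunction of $H(k)$ for $\omega(k)$, smooth in $(y,k)$, and let
$\phi$ be its first component. Differentiating $(H(k)-\omega)\Phi=0$ once and twice
in $k$, we find
\begin{equation}\label{FH}
\langle\Phi,\sigma_1\Phi\rangle=\omega',\qquad
2\langle\Phi,(\sigma_1-\omega')\partial_k\Phi\rangle=\omega''.
\end{equation}

\section{Multi-scale expansion for large times}\label{sec:multi}

From now on we fix an integer $s\ge3$, the numbers $K=2s+2$ and $N=4K+2$, and a
profile
\begin{equation}\label{profile}
A_0\in C_c^\infty\big(\omega'(\K\setminus\mathcal R_N);\C\big).
\end{equation}
Constants may depend on the medium, on $s$ and on $A_0$. They never depend on
$t\ge1$ or on the small parameter $\eps$.

\subsection{Derivation of the amplitude equations}
We introduce a slow variable $Y$, to be set equal to $y$ in the end, and write
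$\xi=Y/t$. Let $I$ be an open neighborhood of $\supp A_0$ with compact closure in
$\omega'(\K\setminus\mathcal R_N)$. Consider the cones
$\Gamma=\{\xi\in\supp A_0\}$ and $\Gamma'=\{\xi\in I\}$ in $\{t\ge1\}$.

\begin{definition}
Let $j\ge1$. A smooth function $W(t,Y,y)$, which is $1$-periodic in $y$ and depends
on $\eps$, belongs to $\cS_j$ if
\[
|\partial_y^l\partial_{t,Y}^{\mathbf m}W|\le
C_{l,\mathbf m,\nu}\,\eps\,(t+|Y|)^{-j/2-|\mathbf m|+\nu}
\]
for all $l$, $\mathbf m$ and all $\nu>0$. It belongs to $\cS_j^\sharp$ if these bounds
hold with $\nu=0$. We use the same notation for functions defined only on $\Gamma'$.
\end{definition}

Clearly $\cS_j\cS_l\subset\cS_{j+l}$, $\partial_{t,Y}\cS_j\subset\cS_{j+2}$ and
$\cS_{j+1}\subset\cS_j^\sharp$. Define $\theta(t,Y)$ on $\Gamma'$ by \eqref{theta},
with a real function $g_\ast$ to be chosen in \eqref{gstar}. Put
\[
k=\partial_Y\theta=k_0(\xi)-\eps^2\varphi'(\xi)\frac{\log t}t,\qquad
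\lambda=-\partial_t\theta-\omega(k).
\]
Since $\omega'(k_0)=\xi$, Taylor's formula gives
\begin{equation}\label{lambda}
k-k_0\in\cS_2,\qquad \lambda-\eps^2\varphi/t\in\cS_4,\qquad \lambda\in\cS_2^\sharp .
\end{equation}
For small $\eps$, the values of $k$ stay in a fixed compact subset of
$\K\setminus\mathcal R_N$, and $|\partial^{\mathbf m}_{t,Y}k|\le Ct^{-|\mathbf m|}$.
Let
\[
L_m=H(mk)-m\omega(k).
\]
This operator is invertible for $2\le|m|\le N$. Moreover, $\ker L_1=\C\Phi$ and
$\ker L_0=\operatorname{ran}\PP$. For $|m|\le1$, we denote by $L_m^{-1}$ the partial
inverse which vanishes on the kernel. The operators $L_m^{-1}$, $|m|\le N$, and
multiplication by smooth functions of $(k,\xi,y)$ preserve the classes $\cS_j$ and
$\cS_j^\sharp$ on $\Gamma'$.

We look for an approximate solution
\begin{equation}\label{ansatz}
\Ua(t,y)=\sum_{|m|\le N}e^{im\theta(t,Y)}W_m(t,Y,y)\Big|_{Y=y},\qquad
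W_{-m}=\overline W_m,
\end{equation}
with $W_0\in\cS_2$, and with $W_m\in\cS_{|m|}$ supported in $\Gamma$ for $m\ne0$.
Replace $n$ by its Taylor polynomial of degree $N$, insert \eqref{ansatz}, and call
$n_m$ the coefficient of $e^{im\theta}$. Up to the Taylor remainder, the left hand
side of \eqref{NLD} is the finite sum $\sum_me^{im\theta}X_m$, where
\begin{equation}\label{Xm}
X_m=iL_mW_m+(\partial_t+\sigma_1\partial_Y-im\lambda)W_m
+\big(iH(mk)+\sigma_1\partial_Y\big)n_me_1 .
\end{equation}
For $m\ne0$, the term $X_m$ is automatically supported in $\Gamma$ and lies in
$\cS_{|m|}$. Since $\PP H(0)=0$, we also have
\begin{equation}\label{PX0}
\PP X_0=\partial_t\PP W_0+\partial_Y\PP\sigma_1(W_0+n_0e_1).
\end{equation}
If $w_m$ denotes the first component of $W_m$, then
\begin{equation}\label{nm}
\begin{gathered}
n_0\equiv2q_2|w_1|^2,\qquad n_2\equiv q_2w_1^2\pmod{\cS_4},\\
n_1\equiv2q_2(w_0w_1+w_2\overline w_1)+3q_3|w_1|^2w_1\pmod{\cS_5}.
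\end{gathered}
\end{equation}
The leading terms of $X_0,X_1,X_2$ therefore vanish if we take
\begin{equation}\label{lead}
W_1=\alpha\Phi,\qquad W_2=\alpha^2\Psi_2,\qquad W_0=|\alpha|^2\Psi_0+\mu,
\end{equation}
where
\[
\Psi_2=-L_2^{-1}H(2k)\,q_2\phi^2e_1,\qquad \Psi_0=-2q_2|\phi|^2e_1 .
\]
Here $\alpha(t,Y)\in\cS_1$ is scalar, and $\mu\in\cS_2$ is real with values in
$\ker L_0$.

The amplitudes $\alpha$ and $\mu$ are determined by the solvability conditions at
the next orders. From \eqref{FH}, \eqref{lambda}, \eqref{PX0}, \eqref{nm} and the
identities $(\partial_t+\xi\partial_Y)k_0=0$, $\omega''(k_0)\partial_Yk_0=1/t$, we
obtain
\begin{equation}\label{amp}
\left\{
\begin{aligned}
\langle\Phi,X_1\rangle&\equiv\mathcal T\alpha
+i\big(g|\alpha|^2+\ell(\mu)-\eps^2\varphi/t\big)\alpha &&\pmod{\cS_5},\\
\PP X_0&\equiv(\partial_t+\mathsf C\partial_Y)\mu+\partial_t\big(|\alpha|^2\psi_0\big)
&&\pmod{\cS_6}.
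\end{aligned}
\right.
\end{equation}
Here $\mathcal T=\partial_t+\xi\partial_Y+\frac1{2t}$. The coefficients, all
evaluated at $k=k_0(\xi)$, are
\begin{gather*}
\psi_0=\PP\Psi_0,\qquad \ell(\mu)=2\omega\,\langle q_2|\phi|^2e_1,\mu\rangle,\\
g=\ell(\Psi_0)+2\omega\,\langle q_2\phi^2e_1,\Psi_2\rangle
+3\omega\int_0^1q_3|\phi|^4\,dy .
\end{gather*}
Both $\ell(\mu)$ and $g$ are {\it real}, the latter because $L_2^{-1}H(2k)$ is
self-adjoint. The second line of \eqref{amp} is the massless Dirac system announced
in the introduction.

Now $(\partial_t+\mathsf C\partial_Y)(t^{-1}f(\xi))=t^{-2}((\mathsf C-\xi)f)'$, and
$\mathsf C-\xi$ is invertible for $|\xi|<c_\ast$. Hence both right hand sides of
\eqref{amp} vanish if
\begin{equation}\label{gstar}
\begin{gathered}
\alpha=A:=\eps t^{-1/2}A_0(\xi),\qquad \mu=|A|^2\xi(\mathsf C-\xi)^{-1}\psi_0,\\
g_\ast=g+\xi\,\ell\big((\mathsf C-\xi)^{-1}\psi_0\big).
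\end{gathered}
\end{equation}

\subsection{Corrections of higher order}
In the following proposition and in Section \ref{sec:lin}, a relation
$f=\mathcal O(h)$ between functions of $(t,y)$ means that $f$ and each of its
derivatives are bounded by a constant times $h$.

\begin{proposition}\label{prop:app}
There is a function $\Ua$ of the form \eqref{ansatz} such that
\begin{equation}\label{sharp}
W_1-A\Phi\in\cS_3,\qquad W_0,W_2\in\cS_2^\sharp,\qquad W_3\in\cS_3^\sharp,
\end{equation}
and such that the remainder $\rho=\partial_t\Ua+iH(\Ua+n(y,\Ua_1)e_1)$ satisfies
\begin{equation}\label{res}
\|\rho(t)\|_s\le C\eps t^{-2K}.
\end{equation}
In particular,
\begin{equation}\label{leadapp}
\Ua=2\re\big(A\,\Phi(y;k_0)e^{i\theta}\big)+\mathcal O\big(\eps(t+|y|)^{-1}\big).
\end{equation}
\end{proposition}

\begin{proof}
We first record how to invert the transport operators. For $l\ge1$ and
$f\in\cS_{l+2}$, the functions
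\[
-\int_0^\infty f(t+r,Y\pm c_\ast r)\,dr\qquad\text{and}\qquad
-\int_1^\infty tf(rt,rY)\,dr
\]
belong to $\cS_l$. For the first, use $t+r+|Y\pm c_\ast r|\ge\frac12(t+r+|Y|)$. These
formulas give right inverses $\cS_{l+2}\to\cS_l$ of $\partial_t+\mathsf C\partial_Y$
on $\{t\ge1\}$ and of $\partial_t+\xi\partial_Y$ on $\Gamma'$. For $l\ge2$ we get in
the same way a right inverse of
$\mathcal T=t^{-1/2}(\partial_t+\xi\partial_Y)t^{1/2}$, which preserves supports in
$\Gamma$.

For odd $j\ge3$, consider the property
\begin{equation}\tag{$P_j$}
\begin{gathered}
X_m\in\cS_j\ \ (m\text{ odd}),\qquad X_m\in\cS_{j+1}\ \ (m\text{ even}),\\
\langle\Phi,X_1\rangle\in\cS_{j+2},\qquad \PP X_0\in\cS_{j+3}.
\end{gathered}
\end{equation}
The choice \eqref{lead}, \eqref{gstar}, with $W_m=0$ for $|m|\ge3$, satisfies
$(P_3)$. Let $j\le N-1$. We pass from $(P_j)$ to $(P_{j+2})$ by adding terms in
$\cS_j$ to the odd harmonics and terms in $\cS_{j+1}$ to the even ones, always
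keeping $W_{-m}=\overline W_m$.

The following rule is read off from \eqref{Xm}. Suppose that we add corrections
$\widetilde W_m\in\cS_l$, $l\ge3$, to harmonics of one parity. If $m$ has this
parity, then $n_m$ changes by an element of $\cS_{l+2}$, and $X_m$ changes by
$iL_m\widetilde W_m$ modulo $\cS_{l+2}$. If $m$ has the other parity, then $n_m$ and
$X_m$ change by elements of $\cS_{l+1}$.

{\it Step 1.} Add $iL_m^{-1}X_m$ to $W_m$ for odd $|m|\le j$. Then recompute the
$X_m$ and do the same for even $|m|\le j+1$. By the rule and \eqref{PX0}, the
property $\PP X_0\in\cS_{j+3}$ is preserved throughout. Recalling that
$X_m\in\cS_{|m|}$, we arrive at
\begin{equation}\label{step1}
X_m\in\cS_{j+2}\ \ (m\text{ odd}),\qquad X_m\in\cS_{j+3}\ \ (m\text{ even}).
\end{equation}

{\it Step 2.} Add the linearization of \eqref{lead}, that is,
\[
\widetilde W_1=\tilde\alpha\Phi,\qquad \widetilde W_2=2A\tilde\alpha\Psi_2,\qquad
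\widetilde W_0=2\re(\overline A\tilde\alpha)\Psi_0+\tilde\mu .
\]
Here $\tilde\alpha\in\cS_j$ is supported in $\Gamma$, and $\tilde\mu\in\cS_{j+1}$ is
real with values in $\ker L_0$. By the definition of $\Psi_0$ and $\Psi_2$, this
preserves \eqref{step1}. As $j\ge3$, the quantities $\langle\Phi,X_1\rangle$ and
$\PP X_0$ change by the linearization of \eqref{amp} at \eqref{gstar}, modulo
$\cS_{j+4}$ and $\cS_{j+5}$ respectively. So $(P_{j+2})$ holds provided that
\begin{align*}
\mathcal T\tilde\alpha+iA\big(2g\re(\overline A\tilde\alpha)+\ell(\tilde\mu)\big)
&=-\langle\Phi,X_1\rangle\in\cS_{j+2},\\
(\partial_t+\mathsf C\partial_Y)\tilde\mu
+2\partial_t\big(\re(\overline A\tilde\alpha)\psi_0\big)&=-\PP X_0\in\cS_{j+3}.
\end{align*}
To solve this system, choose $\hat\alpha\in\cS_j$ with
$\mathcal T\hat\alpha=-\langle\Phi,X_1\rangle$, and put
$\tilde\alpha=\hat\alpha+iA\zeta$ with $\zeta$ real. Then
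$\re(\overline A\tilde\alpha)=\re(\overline A\hat\alpha)$ is known, and the second
equation has a solution $\tilde\mu\in\cS_{j+1}$. Since $\mathcal TA=0$, the first
equation holds if
\[
(\partial_t+\xi\partial_Y)\zeta=-2g\re(\overline A\hat\alpha)-\ell(\tilde\mu)
\quad\text{on }\Gamma'.
\]
The right hand side is real and in $\cS_{j+1}$, so there is a real solution
$\zeta\in\cS_{j-1}$.

By induction we reach $(P_{N+1})$. Including the Taylor remainder, this gives
$\rho=\mathcal O(\eps(t+|y|)^{-N/2})$, which implies \eqref{res} since $N/2=2K+1$.
The first choices of $W_0$ and $W_2$ lie in $\cS_2^\sharp$, and their corrections in
$\cS_4$. For the first choice we also have $X_3\in\cS_3^\sharp$, so the first
correction of $W_3$ lies in $\cS^\sharp_3$, and the later ones in $\cS_5$. This proves
\eqref{sharp}. Together with \eqref{lambda} it yields \eqref{leadapp}.
\end{proof}

\section{Estimates for the linearized equation}\label{sec:lin}

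Let $\beta=(\partial_{U_1}n)(y,\Ua_1)$ and $\delta=\eps t^{-1/2}$. In this section,
$V$ is a real solution of
\begin{equation}\label{lin}
\partial_tV+iH(1+\beta E)V=F
\end{equation}
on an interval $[t_0,T]\subset[1,\infty)$, of class $C^1$ in time with values in every
Sobolev space. By Proposition \ref{prop:app},
\begin{equation}\label{beta}
\beta=\sum_{|m|\le2}e^{im\theta}\beta_m+\mathcal O(\eps t^{-3/2}),\qquad
\beta_{\pm1}\in\cS_1^\sharp,\quad \beta_0,\beta_{\pm2}\in\cS_2^\sharp,
\end{equation}
where $\beta_m$ is supported in $\Gamma$ for $m\neq0$. Our goal is the following
bound.

\begin{proposition}\label{prop:lin}
If $\eps$ is small enough and $V(T)=0$, then
\[
\|V(t)\|_{-1/2}\le Ct^{-1/2}\int_t^Tr\,\|F(r)\|_{-1/2}\,dr,\qquad t_0\le t\le T,
\]
with $C$ independent of $t_0$ and $T$.
\end{proposition}

\subsection{Frequencies near the Dirac point}
We first show that the long waves in $V$, suitably corrected, decouple from the rest
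up to terms of size $t^{-3/2}$.

\begin{lemma}\label{lem:low}
There are $\omega_0>0$, a real function $\chi\in C_c^\infty(\R)$ equal to one on
$[-\omega_0,\omega_0]$, both independent of $\eps$, and operators
$\Lambda(t):H^{-1/2}\to L^2(-\pi,\pi)^2$ such that
\begin{equation}\label{low1}
\big|\,\|\Lambda f\|-\|\chi(H)f\|\,\big|\le C\delta\|f\|_{-1/2}
\end{equation}
for all $f$, and
\begin{equation}\label{low2}
\Big|\frac d{dt}\|\Lambda V\|^2\Big|\le C\|\Lambda V\|\Big(\frac\eps t\|\chi(H)V\|
+\frac\eps{t^{3/2}}\|V\|_{-1/2}+\|F\|_{-1/2}\Big).
\end{equation}
\end{lemma}

\begin{proof}
We apply the multi-scale expansion to the adjoint equation. Take $\chi$ with small
support. Then the only Bloch eigenvalues in $\supp\chi$ are $\tau_\pm(\kappa)$ with
$|\kappa|$ small. Fix a sign, and write $\tau=\tau_\pm(\kappa)$. For a function
$\Theta(t,Y,y,\kappa)$, set
\[
\Op(\Theta)f(y)=\frac1{\sqrt{2\pi}}\int e^{i\kappa y}\chi(\tau(\kappa))\,
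\Theta(t,y,y,\kappa)f(\kappa)\,d\kappa ,
\]
the integral being taken over small $|\kappa|$. Expanding $\chi\Theta$ in a Fourier
series in $\kappa\in(-\pi,\pi)$, one sees that the norm of $\Op(\Theta):L^2\to H^1$ is
controlled by the supremum of finitely many derivatives of $\Theta$. Plancherel's
identity for the Bloch transform gives
\begin{equation}\label{planch}
\sum_\pm\|\Op(\Phi_\pm)^\ast f\|^2=\|\chi(H)f\|^2 .
\end{equation}

Let $D_m=H(\kappa+mk)-m\omega(k)-\tau$. For small $|\kappa|$, the operators
$D_{2}$ and $D_{-2}$ are invertible, since $k\notin\mathcal R_2$. For $m=1$ or $m=-1$,
the operator $D_m$ has exactly one eigenvalue near zero. It is simple and equals
\[
m\omega(k+m\kappa)-m\omega(k)-\tau_\pm(\kappa)
=\kappa\big(\omega'(k)\mp c_\ast+\mathcal O(\kappa)\big).
\]
Since $|\omega'(k)|<c_\ast$ and $\tau(0)=0$, the operator $\tau D_m^{-1}$ {\it extends
smoothly} to $\kappa=0$. Finally, let $\PP(\kappa)$ be the projection onto the span of
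$\Phi_+(\kappa)$ and $\Phi_-(\kappa)$. Then $D_0$ is invertible on the range of
$1-\PP(\kappa)$. We may thus define
\begin{align*}
\Theta_m&=-\tau D_m^{-1}\beta_mE\Phi_\pm, &&|m|=1,\\
F_m&=\tau\beta_mE\Phi_\pm+\sum_{\substack{l+l'=m\\|l|=|l'|=1}}
\beta_lE\,H(\kappa+l'k)\Theta_{l'}, &&|m|\in\{0,2\},\\
\Theta_m&=-D_m^{-1}F_m, &&|m|=2,
\end{align*}
and $\Theta_0=-D_0^{-1}(1-\PP(\kappa))F_0$. Together with their
$\kappa$-derivatives, $\Theta_1$ and $\Theta_{-1}$ lie in $\cS_1^\sharp$, and the other
terms in $\cS_2^\sharp$. Put
\[
R_\pm=\Op(\Phi_\pm)+\sum_{|m|\le2}e^{im\theta}\Op(\Theta_m),\qquad
\Lambda=(R_+^\ast,R_-^\ast).
\]
Then \eqref{low1} follows from \eqref{planch}.

The map $R\mapsto\partial_tR+iHR-iR\tau$ annihilates $\Op(\Phi_\pm)$. On the symbol of
$e^{im\theta}\Op(\Theta)$, it acts as
$iD_m+\partial_t+\sigma_1\partial_Y-im\lambda$. Using \eqref{lambda}, \eqref{beta} and
the definitions above, we find
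\begin{equation}\label{adj}
\partial_tR_\pm+i(1+\beta E)HR_\pm=iR_\pm\tau+i\Op(\PP(\kappa)F_0)+R_\pm',
\end{equation}
where $\|R'_\pm\|_{L^2\to H^1}\le C\eps t^{-3/2}$. By \eqref{lin} and the adjoint of
\eqref{adj},
\[
\partial_t(R_\pm^\ast V)=-i\tau R_\pm^\ast V-i\Op(\PP(\kappa)F_0)^\ast V
+(R'_\pm)^\ast V+R_\pm^\ast F .
\]
Since $\tau$ is real, it remains to estimate the second term on the right.

We may take $\chi$ even, so that $\chi(\tau_+)=\chi(\tau_-)$. Write
$\PP(\kappa)F_0=f^+\Phi_++f^-\Phi_-$ with scalar functions $f^\pm(t,Y,\kappa)$. Cut
these off outside a neighborhood of $\supp\chi(\tau)$ and expand them as
$\sum_jf^\pm_j(t,Y)e^{ij\kappa}$. The coefficients do not depend on the periodic
variable, and therefore
\[
|f_j^\pm|+t|\partial_Yf_j^\pm|\le C\eps t^{-1}(1+|j|)^{-2}.
\]
By \eqref{planch}, the term in question is bounded by
$\sum_{j,\pm}\|\chi(H)\overline{f_j^\pm}V\|$. For a scalar function $f$ we have
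$[H,f]=-i\sigma_1\partial_yf$. Write $\chi(H)=\chi_1(H)(H+i)^{-1}$, and express
$\chi_1(H)$ through the group $e^{irH}$. This gives
$\|[\chi(H),f]V\|\le C\|\partial_yf\|_{L^\infty}\|V\|_{-1}$. The sum is thus at most
$C\eps t^{-1}\|\chi(H)V\|+C\eps t^{-2}\|V\|_{-1}$, and \eqref{low2} follows.
\end{proof}

\subsection{Wave action}
Let $P_+$, $P_0$, $P_-$ be the spectral projections of $H$ for $(\omega_0,\infty)$,
$[-\omega_0,\omega_0]$, $(-\infty,-\omega_0)$. We say that an operator has {\it order}
$l$ and {\it size} $h$ if, for every $r\in\R$, it maps $H^r$ to $H^{r-l}$ with norm at
most $C_rh$.

\begin{lemma}\label{lem:syl}
Let $Z=P_+ZP_-$ have order zero, and let $[H,Z]$ have order zero and size $h$. Then
$Z$ has order $-1$ and size $h$. In particular, if $f=\mathcal O(h)$ is scalar, then
$P_+fP_-$ and $P_+f\sigma_3P_+$ have order $-1$ and size $h$.
\end{lemma}

\begin{proof}
We have $[H,Z]=|H|Z+Z|H|$, and so $Z=\int_0^\infty e^{-r|H|}[H,Z]e^{-r|H|}\,dr$. Since
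$\int_0^\infty\||H|^{1/2}e^{-r|H|}f\|^2dr\le\frac12\|f\|^2$, the Cauchy--Schwarz
inequality gives
\[
\big\||H|^{1/2}Z|H|^{1/2}\big\|\le\tfrac12\big\|[H,Z]\big\|.
\]
The first claim follows by applying this to $|H|^lZ|H|^{-l}$, $l\in\R$. For the
second, use $[H,f]=-i\sigma_1\partial_yf$ and $\sigma_3P_+=P_-\sigma_3$.
\end{proof}

\begin{lemma}\label{lem:action}
There are operators $B(t)=P_+B(t)$ such that $B-P_+$ has order zero and size
$\delta$, and such that $z=BV$ satisfies
\[
\Big|\frac d{dt}\langle H^{-1}z,z\rangle\Big|\le C\|V\|_{-1/2}
\Big(\frac\eps t\|V\|_{-1/2}+\delta\|P_0V\|+\|F\|_{-1/2}\Big).
\]
\end{lemma}

\begin{proof}
{\it Step 1: a superposition of Bloch waves.} For $t\in\R$ and $\eta\ge0$, let
\[
\mathsf b(t,\eta,y)=4q_2(y)\re\int_\K\Big(\frac{|\omega''|}{2\pi}\Big)^{1/2}
\eps A_0(\omega')\,e^{-i\eps^2\varphi(\omega')\eta-i\pi/4}\,
\phi(y;\kappa)\,e^{i(\kappa y-\omega t)}\,d\kappa,
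\]
where $\omega=\omega(\kappa)$. All derivatives of $\mathsf b$ are bounded by $C\eps$.
As $\omega''<0$, we can apply stationary phase \cite[Thms.~7.7.1 and 7.7.5]{Ho}, with
the periodic variable as a parameter. For $t\ge\frac12$, the leading term is bounded
by $C\eps t^{-1/2}$ and the error by $C\eps t^{-3/2}(1+\eta)^C$, uniformly in $y$. The
same holds for derivatives. At $\eta=\log t$, the leading term is
$4q_2\re(A\phi(y;k_0)e^{i\theta})$. Hence \eqref{leadapp} gives
\begin{equation}\label{bb}
\beta=\mathsf b(t,\log t,\cdot)+\mathcal O(\eps/t),\qquad
\partial_t\beta=(\partial_t\mathsf b)(t,\log t,\cdot)+\mathcal O(\eps/t).
\end{equation}
Distinguishing the cases $|r|\le t/2$ and $|r|>t/2$, we also obtain
\begin{equation}\label{bshift}
|(\partial_{t,y}^{\mathbf m}\mathsf b)(t+r,\log t,y)|\le C_{\mathbf m}\,\delta\,(1+|r|),
\qquad r\in\R .
\end{equation}

{\it Step 2: symmetrization.} Let $a=\sqrt{1+\beta}$,
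$\mathsf M=\operatorname{diag}(a^{1/2},a^{-1/2})$ and $\widetilde V=\mathsf MV$. Then
\[
(\partial_t+iH)\widetilde V=Q\widetilde V+\mathsf MF,\qquad
Q=(\partial_t\mathsf M)\mathsf M^{-1}-i\mathsf MH(1+\beta E)\mathsf M^{-1}+iH .
\]
Since $\mathsf M\sigma_1(1+\beta E)\mathsf M^{-1}=a\sigma_1$, the operator $Q+iH(a-1)$
is multiplication by a smooth matrix function of
$(y,\beta,\partial_t\beta,\partial_y\beta)$, which vanishes when its last three
arguments do. So $Q$ has order one and size $\delta$.

Write $\mathcal DZ=\partial_tZ+i[H,Z]$, where $\partial_t$ is taken at fixed $\eta$.
The part of $Q$ which is linear in $\beta$, with $\beta$ replaced by $\mathsf b$, is
\begin{equation}\label{Q1}
Q_1(t,\eta)=-iH\mathsf bE+\tfrac14\mathcal D(\mathsf b\sigma_3)
=-\tfrac i2H\mathsf b+\tfrac14(\partial_t\mathsf b-\sigma_1\partial_y\mathsf b)\sigma_3 .
\end{equation}
By \eqref{bb},
\begin{equation}\label{Q2}
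Q=Q_1(t,\log t)-iHa_2+\mathsf N,
\end{equation}
where $a_2=a-1-\frac12\mathsf b$ is a real scalar function, $\mathsf N$ is a matrix
function, and both are $\mathcal O(\eps/t)$.

{\it Step 3: removal of the coupling between $P_+$ and $P_-$.} By
Lemma~\ref{lem:band}(3) and compactness, there is $d>0$ such that
\begin{equation}\label{nodecay}
\max\{\omega(k_1),\omega_0\}+\max\{\omega(k_2),\omega_0\}-\omega(k_1-k_2)\ge d
\quad\text{for all }k_1,k_2\in\R .
\end{equation}
Consider the operators
\[
J(r)=e^{irH}P_+Q_1(t+r,\eta)P_-e^{-irH}.
\]
They have order zero, by \eqref{Q1} and Lemma \ref{lem:syl}, and
$\mathcal DJ=\partial_rJ$. The operator $Q_1(t+r,\eta)$ is an integral over $\kappa$ of
terms which depend on $r$ through $e^{\mp i\omega(\kappa)r}$ and shift the
quasi-momentum by $\pm\kappa$. In $J(r)$, such a term couples a Bloch mode
$(k_2,\tau_2)$ with $\tau_2<-\omega_0$ to modes $(k_1,\tau_1)$ with $\tau_1>\omega_0$
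and $k_1-k_2\equiv\pm\kappa$ modulo $2\pi$. The matrix element oscillates in $r$ with
frequency $\tau_1-\tau_2\mp\omega(\kappa)$, which is at least $d$ by \eqref{nodecay}.
Choose a Schwartz function $h_0$ with integral one and Fourier transform supported in
$(-d,d)$. It follows that $\int h_0(r)J(r)\,dr=0$.

The function $h(r)=\mathbf 1_{r>0}-\int_{-\infty}^rh_0$ decays rapidly. Define
\[
Z_-=\int_\R h(r)J(r)\,dr,\qquad Z_+=-\tfrac14P_+\mathsf b\sigma_3P_+,\qquad Z=Z_++Z_- .
\]
An integration by parts gives $\mathcal DZ_-=-J(0)=-P_+Q_1P_-$. Together with
\eqref{Q1}, this yields
\begin{equation}\label{homol}
\mathcal DZ+P_+Q_1(P_++P_-)=-iHP_+\mathsf bEP_+ .
\end{equation}
From now on, all operators are evaluated at $\eta=\log t$. By \eqref{bshift}, the
operators $Z_-$, $\partial_tZ_-$ and $J(0)$ have order zero and size $\delta$, and
hence so does $i[H,Z_-]=-J(0)-\partial_tZ_-$. By Lemma \ref{lem:syl}, $Z$ has order
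$-1$ and size $\delta$. Moreover, $\partial_\eta Z$ has order zero and size $\eps$.

{\it Step 4: conclusion.} Let $B=(P_++Z)\mathsf M$, so that
$z=P_+\widetilde V+Z\widetilde V$. By \eqref{Q2} and \eqref{homol},
\[
\partial_tz=-iHP_+(1+\mathsf bE+a_2)z+P_+QP_0\widetilde V+Q'\widetilde V+BF,
\]
where
\[
Q'=iHP_+(\mathsf bE+a_2)Z-iHP_+a_2P_-+P_+\mathsf N(1-P_0)+ZQ+t^{-1}\partial_\eta Z .
\]
Each term of $Q'$ has order zero and size $\eps/t$; for the second one, use
Lemma~\ref{lem:syl}. Furthermore,
\[
\|P_+QP_0\widetilde V\|_{-1/2}\le C\delta\|P_0\widetilde V\|
\le C\delta\|P_0V\|+C\delta^2\|V\|_{-1/2}.
\]
The first term of $\partial_tz$ contains all remaining resonant interactions. Its
inner product with $H^{-1}z$ is $-i\langle z,(1+\mathsf bE+a_2)z\rangle$, which is
purely imaginary. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lin}]
Let $\mathcal N^2=\langle H^{-1}z,z\rangle+t\|\Lambda V\|^2$. Since $V$ is real,
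$P_-V=\overline{P_+V}$. By Lemma \ref{lem:action} and \eqref{low1},
\[
\|V\|_{-1/2}\le C\|P_+V\|_{-1/2}+C\|\chi(H)V\|\le C\mathcal N+C\delta\|V\|_{-1/2}.
\]
For small $\eps$, the last term can be absorbed. Using \eqref{low1} again, we get
\[
\|V\|_{-1/2}\le C\mathcal N,\qquad \|P_0V\|\le\|\chi(H)V\|\le Ct^{-1/2}\mathcal N .
\]
Insert these bounds into \eqref{low2} and Lemma \ref{lem:action}. As the derivative of
the weight $t$ contributes a nonnegative term, we obtain
\[
\frac d{dt}\mathcal N^2\ge-\frac{C\eps}t\mathcal N^2-Ct^{1/2}\|F\|_{-1/2}\,\mathcal N .
\]
If $C\eps\le1$, then
$\frac d{dt}(t\mathcal N^2)\ge-Ct\|F\|_{-1/2}(t\mathcal N^2)^{1/2}$. Integration from
$t$ to $T$ finishes the proof.
\end{proof}

\section{Nonlinear stability and global existence}\label{sec:stab}

Let $U=\Ua+V$ be a solution of \eqref{NLD} on $[t_0,T]$ which belongs to every Sobolev
space. Then $V$ solves \eqref{lin} with
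\begin{equation}\label{F}
F=-\rho-iH\big(n(y,\Ua_1+V_1)-n(y,\Ua_1)-\beta V_1\big)e_1 .
\end{equation}
This source term loses a derivative, so we need one more estimate, for the
derivatives of highest order. It reflects the fact that very short waves travel at
speed $1>c_\ast$, and thus cross regions of compression and rarefaction in turn.

\begin{lemma}\label{lem:top}
Let $\eps$ be small enough, $V(T)=0$, and $\|V(t)\|_s\le\eps^{1/2}t^{-2}$ on
$[t_0,T]$. Then, with $C$ independent of $t_0$ and $T$,
\[
\|V(t)\|_s\le C\int_t^Tr^{1/2}\big(r^{2s-1}\|V(r)\|_{-1/2}+\|\rho(r)\|_s\big)\,dr .
\]
\end{lemma}

\begin{proof}
Let $G=\partial_y^sV$ and $\mathsf a=1+(\partial_{U_1}n)(y,U_1)$. The function
$\mathsf a-1-\beta$ and its first derivatives in $(t,y)$ are bounded by $Ct^{-2}$.
Differentiating the equation $s$ times and using $H^1\subset L^\infty$, we find
\[
\partial_tG+\mathsf A\partial_yG+\mathsf BG=f,
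\]
where
\begin{gather*}
\mathsf A=\begin{pmatrix}0&1\\ \mathsf a&0\end{pmatrix},\qquad
\mathsf B=\begin{pmatrix}0&-b\\ b(1+\beta)+(s+1)\partial_y\beta&0\end{pmatrix},\\
\|f\|\le C\big(\|V\|_{s-1}+\|V\|_s^2+\|\rho\|_s\big).
\end{gather*}
For real functions $d_0,d_1=\mathcal O(\delta)$, let
\[
\mathsf S=\begin{pmatrix}(1+d_0)\mathsf a&d_1\\ d_1&1+d_0\end{pmatrix}.
\]
The matrix $\mathsf S\mathsf A$ is symmetric. Hence
$\frac d{dt}\langle\mathsf SG,G\rangle=\langle\mathsf KG,G\rangle
+2\langle\mathsf Sf,G\rangle$ with
$\mathsf K=\partial_t\mathsf S+\partial_y(\mathsf S\mathsf A)-\mathsf S\mathsf B
-\mathsf B^\top\mathsf S$. Up to an error bounded by $C(\eps t^{-1}+t^{-2})$, the
matrix $\mathsf K$ equals
\[
\big(\partial_td_0+\partial_yd_1+\tfrac12\partial_t\beta\big)
+\big(\partial_td_1+\partial_yd_0-s\partial_y\beta\big)\sigma_1+d_3\sigma_3,
\qquad d_3=\tfrac12\partial_t\beta-2bd_1 .
\]

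The first two terms are $\mathcal O(\eps/t)$ if
\begin{equation}\label{weights}
(\partial_t\pm\partial_y)(d_0\pm d_1)=-\tfrac12\partial_t\beta\pm s\partial_y\beta
+\mathcal O(\eps/t).
\end{equation}
By \eqref{beta}, the right hand side has the form
$\re(e^{i\theta}f_\pm)+\mathcal O(\eps/t)$, with $f_\pm\in\cS_1^\sharp$ supported in
$\Gamma$. Since $0<\omega(k)<|k|<\pi$, the operators $-i\omega(k)\pm(ik+\partial_y)$
are invertible on periodic functions. We thus solve \eqref{weights} by
\[
d_0\pm d_1=\re\Big(e^{i\theta}\big(-i\omega(k)\pm(ik+\partial_y)\big)^{-1}f_\pm\Big).
\]

To remove the third term, we use the equations for $G_2$ and $\partial_y^{s-1}V_1$ and
integrate by parts once. This gives
\[
\Big|\frac d{dt}\int d_3G_2\,\partial_y^{s-1}V_1\,dy
-\int d_3\big(\mathsf aG_1^2-G_2^2\big)dy\Big|
\le C\|V\|_s\big(\|V\|_{s-1}+\|\rho\|_s\big).
\]
The derivative of $\|V\|_{s-1}^2$ obeys the same bound, and
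$|d_3(\mathsf a-1)|\le C(\eps t^{-1}+t^{-2})$. For small $\eps$, the energy
\[
\mathcal E=\langle\mathsf SG,G\rangle-\int d_3G_2\,\partial_y^{s-1}V_1\,dy+\|V\|_{s-1}^2
\]
is therefore equivalent to $\|V\|_s^2$ and satisfies
\[
\Big|\frac{d\mathcal E}{dt}\Big|\le C\Big(\frac\eps t+\frac1{t^2}\Big)\mathcal E
+C\mathcal E^{1/2}\big(\|V\|_{s-1}+\|\rho\|_s\big).
\]
Splitting at frequency $t^2$, we have
$\|V\|_{s-1}\le Ct^{-2}\|V\|_s+Ct^{2s-1}\|V\|_{-1/2}$. If $C\eps\le1$, the claim now
follows from Gronwall's lemma, applied backwards from $T$.
\end{proof}

We can now state and prove the main result.

\begin{theorem}\label{thm:main}
Let Assumption \ref{ass} hold, let $s\ge3$ be an integer, and let $A_0$ satisfy
\eqref{profile} with $N=8s+10$. Then there are $\eps_0,C>0$ such that, for
$0<\eps\le\eps_0$, the Euler equations \eqref{NLD} have a real solution
\[
U\in C([1,\infty);H^s(\R))\cap C^1([1,\infty);H^{s-1}(\R))
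\]
with the following properties. Let $\theta$ be given by \eqref{theta} and
\eqref{gstar}, and let
\[
U^0(t,y)=2\eps t^{-1/2}\re\Big(A_0(y/t)\,\Phi\big(y;k_0(y/t)\big)e^{i\theta(t,y)}\Big).
\]
Then, for all $t\ge1$,
\[
\|U(t)\|_s\le C\eps,\quad \|U(t)-U^0(t)\|_s\le\frac{C\eps}{\sqrt t},\quad
\|U(t)-U^0(t)\|_{W^{s-1,\infty}}\le\frac{C\eps}t .
\]
Moreover, $\|U(t)\|^2\to2\eps^2\|A_0\|^2$ as $t\to\infty$.
\end{theorem}

\begin{proof}
Near $U=0$, equation \eqref{NLD} is a symmetrizable hyperbolic system, whose
coefficients have bounded derivatives of all orders. We use the classical local
theory \cite[Ch.~2]{Ma}, in both directions of time. Small data in $H^s$ generate a
solution in $C_tH^s\cap C^1_tH^{s-1}$, which is unique among Lipschitz solutions. It
can be continued, with any additional Sobolev regularity of the data, as long as its
$H^s$ norm stays small.

For $T>1$, let $U^T=\Ua+V^T$ be the solution with $V^T(T)=0$. Suppose that it exists
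on $[t_0,T]\subset[1,T]$ and satisfies there
\begin{equation}\label{boot}
\|V^T(t)\|_s\le\eps^{1/2}t^{-K}.
\end{equation}
By \eqref{F} and \eqref{res},
\[
\|F\|_{-1/2}\le\|\rho\|_s+C\|V^T\|_s^2\le C\eps t^{-2K}.
\]
Proposition \ref{prop:lin} gives $\|V^T(t)\|_{-1/2}\le C\eps t^{3/2-2K}$. Since
$K=2s+2$, Lemma \ref{lem:top} then yields
\begin{equation}\label{improved}
\|V^T(t)\|_s\le C\eps\int_t^\infty r^{2s+1-2K}\,dr\le C\eps t^{-K}.
\end{equation}
The constant does not depend on $t_0$ or $T$. If $C\eps_0^{1/2}\le\frac12$, this
improves \eqref{boot}. By continuity, $U^T$ exists on $[1,T]$ and satisfies
\eqref{improved} there.

By the equation, $\partial_tU^T$ is bounded in $H^{s-1}$. The Arzel\`a--Ascoli theorem
provides a sequence $T\to\infty$ along which $U^T$ and $\partial_yU^T$, and hence also
$\partial_tU^T$, converge locally uniformly on $[1,\infty)\times\R$. The limit $U$ is a
Lipschitz solution of \eqref{NLD}, and $\|U(t)-\Ua(t)\|_s\le C\eps t^{-K}$ for every
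$t\ge1$. By uniqueness it coincides with the solution given by the local theory, and
so it has the stated continuity in time. The three estimates follow from
\eqref{leadapp}.

Finally, substitute $y=t\xi$ in $\|U^0(t)\|^2$ and expand the periodic factors in
Fourier series. The mean value of $|\Phi|^2$ contributes $2\eps^2\|A_0\|^2$. All other
terms tend to zero after an integration by parts in $\xi$, since $2k_0\notin2\pi\Z$.
\end{proof}

\begin{remark}
The solutions are of class $C^2$, and $v$ is bounded above and below, so they are also
classical solutions in Eulerian coordinates. No convexity of the pressure was used.
The theorem thus applies equally to one-dimensional elastic media with smooth
periodic density and stress--strain law, written in the mass coordinate, whenever
the impedance is not constant.
\end{remark}

\begin{remark}
The solutions are small, they are selected by their behavior as $t\to+\infty$, and
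$\eps_0$ depends on $s$ and $A_0$. We do not claim that they exist for all negative
times, or that an open set of initial data is free of shocks. The solitary waves of
moderate amplitude computed in \cite{LY, KR} are also not covered. Smoothness of the
medium is used in Lemma \ref{lem:top}, so layered media with jumps would need a
different argument.
\end{remark}

\section{The case of constant entropy}\label{sec:const}

We close by showing that the condition on $c$ in Assumption \ref{ass} cannot be
dropped. For a polytropic gas, this gives a complete answer to the question of
Section \ref{sec:intro} for small waves in smooth media.

\begin{corollary}
Let $p=e^Sv^{-\gamma}$ with $\gamma>1$, let $(v_0,0,S)$ be a smooth periodic state of
rest, and let $s\ge3$ be an integer. The following are equivalent:
\begin{enumerate}
\item The entropy $S$ is not constant.
\item For every $\eps>0$, system \eqref{euler} has a solution with entropy $S$ such
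that $(v-v_0,u)\in C([0,\infty);H^s(\R))$ and
$0<\sup_{t\ge0}\|(v-v_0,u)(t)\|_s\le\eps$.
\end{enumerate}
\end{corollary}

\begin{proof}
We have $c^2=\gamma p_0/v_0$ and $v_0^\gamma=e^S/p_0$, so (1) is equivalent to
Assumption \ref{ass}. The change of variables of Section \ref{sec:pre} preserves $H^s$.
Hence (2) follows from Theorem \ref{thm:main} and a shift in time.

For the converse we recall the argument of \cite{Lax}. Let $S$ be constant, and
consider a small global solution. Put $c(v)=\sqrt{-\partial_vp}$ and
$r_\pm=u\mp\int_{v_0}^vc$. Then $(\partial_t\pm c\,\partial_x)r_\pm=0$, and
$z_\pm=c^{1/2}\partial_xr_\pm$ satisfies
\[
(\partial_t\pm c\,\partial_x)z_\pm=-\frac{\partial_v^2p}{4c^{5/2}}\,z_\pm^2 .
\]
The fraction is bounded below by a positive constant, so a negative value of $z_\pm$
leads to blow-up in finite time. Thus $r_+$ and $r_-$ are nondecreasing in $x$. As they
vanish at $x=\pm\infty$, they vanish identically, and (2) fails.
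\end{proof}

\end{document}
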